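\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition} \newtheorem{df}[thm]{Definition}
\theoremstyle{remark} \newtheorem{rmk}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cp}{\mathbb{C}P(2)}
\newcommand{\PZ}{\mathcal{P}_0}
\newcommand{\PT}{\mathcal{P}_0^{\mathrm{top}}}
\newcommand{\tld}[1]{\widetilde{#1}}
\newcommand{\nul}{\operatorname{null}}

\title{Topological Positivity of Knots is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A knot in $S^3$ is topologically $0$-positive if it bounds a locally flat, nullhomologous disk in a simply-connected positive-definite $4$-manifold. We prove that no algorithm recognizes such knots. The problem remains undecidable when the $4$-manifold is a fixed punctured $\#_k\cp$ with $k\geq 14$. It is likewise undecidable whether a closed $3$-manifold bounds a positive-definite topological $4$-manifold. The main tool is a rigidity theorem, proved with $L^2$-signatures, which transfers information about the fundamental group from one definite filling to all others. In contrast, a knot whose Alexander polynomial has no multiple root on the unit circle is topologically $0$-positive exactly when its signature function is non-positive.
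\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Which $3$-manifolds bound positive-definite $4$-manifolds, and which knots bound disks in them? Cochran and Gompf \cite{CG} approached the first question by writing $M_1\geq M_0$ when a smooth positive-definite cobordism runs from $M_0$ to $M_1$. For the second, Cochran, Harvey and Horn \cite{CHH} introduced the class $\PZ$ of knots that bound a smooth nullhomologous disk in a simply-connected positive-definite $4$-manifold. It is the first term of their positive filtration of the concordance group.

Cochran and Tweedy \cite{CTw} set out to characterize this class, for links as well as knots. They described the links that are slice in some $\#_k\cp$ as those concordant to a ribbon link with generalized positive crossings added. They also found obstructions coming from signatures, Milnor's invariants and the Conway polynomial. The description produces every such link but does not recognize one, and the obstructions are only necessary conditions.

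One might hope to close this gap in the topological category, where gauge theory imposes no restrictions and Freedman's theorems are available. Let $\PT$ be the locally flat analogue of $\PZ$ (Definition~\ref{def:slice}). Throughout, ``slice in $X$'' requires the disk to be nullhomologous. Our main result is that $\PT$ has no effective characterization.

{
\renewcommand{\thethm}{\ref{thm:main}}
\begin{thm}
No algorithm decides, from a diagram of a knot $K\subset S^3$, whether $K\in\PT$. For each fixed $k\geq 14$, no algorithm decides whether $K$ is topologically slice in a punctured $\#_k\cp$.
\end{thm}
\addtocounter{thm}{-1}
}

The same examples apply to the question about $3$-manifolds.

{
\renewcommand{\thethm}{\ref{cor:3mfd}}
\begin{cor}
No algorithm decides whether a closed oriented $3$-manifold $M$ bounds a positive-definite topological $4$-manifold. No algorithm decides whether there is a smooth positive-definite cobordism from some homology sphere to $M$.
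\end{cor}
\addtocounter{thm}{-1}
}

The difficulty is caused entirely by multiple roots of the Alexander polynomial on the unit circle. In their absence the signature obstruction of \cite{CHH,CTw} is complete.

{
\renewcommand{\thethm}{\ref{cor:simple}}
\begin{cor}
Suppose that $\Delta_K$ has no multiple root on the unit circle. Then $K\in\PT$ if and only if $\sigma_K(\omega)\leq 0$ for every unit complex number $\omega$ with $\Delta_K(\omega)\neq 0$.
\end{cor}
\addtocounter{thm}{-1}
}

The closest earlier result is due to Kjuchukova, Miller, Ray and Sakall{\i} \cite{KMRS}. They showed that the signature decides whether a genus one knot is topologically slice in some $\#_k\cp$, and they expected further obstructions in higher genus. The knots used for Theorem~\ref{thm:main} have vanishing signature function, so they confirm this expectation.

Undecidability in topology goes back to Markov's work on $4$-manifolds \cite{Ma}. See \cite{KLR} for recent refinements and \cite{GGS} for higher-dimensional knots. For classical links, de Mesmay, Rieck, Sedgwick and Tancer \cite{MRST} proved that computing the $4$-ball Euler characteristic is NP-hard. In Theorem~\ref{thm:main} the input is a classical knot and the $4$-manifold is simply-connected. The only group that can have a difficult word problem is that of the complement of a disk which we are not given.

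The heart of the proof is therefore to control that unknown group. In Section~\ref{sec:handle} we realize a prescribed group $\Gamma$ by a disk exterior in $\#_k\cp$ whose intersection form is positive on all $2$-\emph{chains}, in every unitary representation. In Section~\ref{sec:obstruction} we infect the boundary knot and show that any positive-definite filling of the result must retain a large part of $\Gamma$. This obstructs positivity when a certain infection curve $\eta$ is detected by a suitable tower of finite covers. If instead $\eta$ is trivial in $\Gamma$, then Section~\ref{sec:pos} provides a disk. Section~\ref{sec:undecidable} combines the two cases with a theorem of Kharlampovich, Myasnikov and Sapir \cite{KMS}, using groups constructed in Appendix~\ref{sec:groups}. Section~\ref{sec:signatures}, which proves Corollary~\ref{cor:simple}, is independent of the rest.

Several ingredients are borrowed. The use of $L^2$-signatures over solvable quotients is due to Cochran, Orr and Teichner \cite{COT1}. Infecting by a knot whose signature exceeds the Cheeger--Gromov bound is an idea of Cochran and Teichner \cite{CTe}. Cochran, Friedl and Teichner \cite{CFT} showed that infection along a curve which is nullhomotopic in a slice disk exterior preserves topological sliceness. The new step is Lemma~\ref{lem:inequality}, which turns definiteness into an inequality for cochains.

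We do not determine whether the smooth class $\PZ$ is decidable, since the disks of Section~\ref{sec:pos} are only locally flat. The cases $k\leq 13$, which include sliceness in $B^4$, also remain open.

\section{An operation preserving topological positivity}\label{sec:pos}

Manifolds are compact, connected and oriented. A $4$-manifold $W$ is \textbf{positive-definite} if the intersection form on $H_2(W;\Q)$ is positive-definite. We write $X_k$ for $\#_k\cp$ minus an open ball. The exterior of a knot $K$ is $E_K$ and its zero-surgery is $M_K$. Commutators are $[u,v]=uvu^{-1}v^{-1}$.

\begin{df}\label{def:slice}
Let $X$ be a topological $4$-manifold with $\partial X=S^3$. A knot $K$ is \textbf{topologically slice in $X$} if it bounds a locally flat, properly embedded disk which is trivial in $H_2(X,\partial X)$. We write $K\in\PT$ if this holds for some simply-connected positive-definite $X$.
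\end{df}

The exterior of such a disk has boundary $M_K$ and has the same intersection form as $X$. So if $K\in\PT$, then $M_K$ bounds a positive-definite topological $4$-manifold.

\begin{df}
Let $R$ and $J$ be knots, and consider an unlink in $S^3$, disjoint from $R$, whose components have linking number zero with $R$. Replace a tubular neighborhood of each component by a copy of $E_J$, gluing the meridian of $J$ to the longitude of the component and the longitude of $J$ to its meridian. The resulting manifold is $S^3$. The image $K$ of $R$ is the result of \textbf{infecting $R$ by $J$} along the unlink.
\end{df}

The same replacements turn $M_R$ into $M_K$. We will use three theorems of Freedman. Write $ks$ for the Kirby--Siebenmann invariant, which is additive under gluing along $3$-manifolds.

\begin{enumerate}[(F1)]
\item Every homology $3$-sphere bounds a contractible topological $4$-manifold, and $ks$ of this manifold is the Rokhlin invariant of its boundary \cite{F1,FQ}.
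\item A closed simply-connected topological $4$-manifold is determined by its intersection form and $ks$ \cite{F1,FQ}.
\item An untwisted Whitehead double of a boundary link, with any choice of clasps, is topologically slice in $B^4$ \cite{F2}.
\end{enumerate}

The following adapts the main idea of \cite{CFT} to $X_k$.

\begin{prop}\label{prop:absorb}
Let $R$ bound a smooth nullhomologous disk in $X_k$ with exterior $V$. Let $K$ be obtained by infecting $R$, by a knot $J$ of Arf invariant zero, along an unlink $\xi_0\cup\dots\cup\xi_m\cup\eta$. Suppose that the $\xi_j$ bound disjoint smoothly embedded disks in $V$, and that $\eta$ bounds a singular disk in $V$ which is trivial in $H_2(X_k,\partial X_k)$. Then
\begin{enumerate}
\item $K$ is topologically slice in $X_k$, and
\item there is a smooth positive-definite cobordism from a homology sphere to $M_K$.
\end{enumerate}
\end{prop}

\begin{proof}
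Let $D$ be the disk bounded by $\xi_j$, with tubular neighborhood $D\times D^2$. The manifold $E_J\cup(D\times\partial D^2)$ is $1/n$-surgery on $J$ for some integer $n$, so it is a homology sphere with Rokhlin invariant zero. By (F1) it bounds a contractible manifold $Z$ with $ks(Z)=0$. Replace $D\times D^2$ by $Z$. On the boundary this performs the infection along $\xi_j$.

Doing so for every $j$ changes $V\subset X_k$ into $V'\subset X'$, where $\partial X'=S^3$ and $ks(X')=0$. The usual degree one map $E_J\to\partial D\times D^2$ and the identity of $D\times\partial D^2$ extend to a map $Z\to D\times D^2$. We obtain homotopy equivalences $V'\to V$ and $X'\to X_k$ which preserve boundaries and have degree one. Thus $X'$ is simply-connected with the intersection form of $X_k$, the slice disk is still nullhomologous, and $\eta$ bounds a singular disk $\Delta\subset V'$ which is trivial in $H_2(X',\partial X')$.

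The complement of a point in $V'$ is smoothable \cite[Section 8.2]{FQ}, so we may take $\Delta$ to be immersed with transverse double points. A regular neighborhood $T$ of $\Delta$ is a kinky handle. Because $[\Delta]=0$, the Seifert framing of $\eta$ is the framing whose parallel disk meets $\Delta$ algebraically zero times. In the standard diagram of a kinky handle \cite[Section 6.1]{GS}, $\eta$ is an unknot, this framing is zero, and the dotted circles are untwisted Whitehead doubles of parallel meridians of $\eta$.

Replacing a neighborhood of $\eta$ in $\partial T$ by $E_J$ therefore gives zero-surgery on a Whitehead double of a link of untwisted parallel copies of $J$. The parallel copies form a boundary link, so the double is topologically slice by (F3). Let $T'$ be the exterior of its slice disks, let $C$ be the closure of $X'-T$, and put $X''=C\cup T'$. Then $\partial X''=S^3$, and the slice disk, which lies in $C$, now has boundary $K$.

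We identify $X''$. The group $\pi_1(C)$ is normally generated by a meridian of $\eta$, which lies in $\partial X''=S^3$. The group $\pi_1(T')$ is normally generated by meridians of the doubled link, which lie in $C$. Hence $X''$ is simply-connected. Since $\chi(T')=\chi(T)$, we have $b_2(X'')=k$. Since $[\Delta]=0$, an orthonormal basis of $H_2(X')$ can be represented by cycles in $C$. These cycles are orthonormal in $X''$, so they form a basis of $H_2(X'')$. They meet the slice disk algebraically zero times, so that disk is nullhomologous.

Finally, $ks(T')=0$ because adding $2$-handles to $T'$ gives $B^4$. Hence $ks(X'')=ks(X')=0$. By (F2), $X''$ is homeomorphic to $X_k$, which proves (1).

For (2), start again with smoothly immersed disks in $V$ for all the infection curves, in general position. Blowing up with $\cp$ removes an intersection point of either sign, at the cost of changing homology classes and framings. So the curves bound disjoint embedded disks in some $V\#(\#_l\cp)$. The replacement in the first paragraph allows any framing. Applying it to all of these disks gives a positive-definite filling of $M_K$ which is smooth outside finitely many interior contractible pieces. Delete these pieces, and join the new boundary components by drilling out arcs.
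\end{proof}

\section{Uniformly positive handlebodies}\label{sec:handle}

Let $V$ be a $4$-dimensional handlebody with one $0$-handle and no handles of index above two. It collapses to a presentation complex $P$ for $\Gamma=\pi_1(V)$. Choose two homotopy inverses $P\to V$ of the collapse in general position, so that their images meet in finitely many transverse points interior to $2$-cells. Count these points with signs and elements of $\Gamma$, and take the Hermitian part of the resulting matrix. We call this an \textbf{intersection matrix} $L$ of $V$. It has entries in $\Q\Gamma$ and is indexed by the $2$-handles. It depends on the choices, but the construction gives the following properties.

\begin{enumerate}[(L1)]
\item For any unitary representation $H$ of $\Gamma$, the twisted intersection form of $V$ is the restriction of $\langle L\,\cdot,\cdot\rangle$ to the cycles in $C_2(P;H)$.
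\item If another $2$-handle is attached, then the image of $L$, enlarged by one row and one column, is an intersection matrix of the new handlebody.
\item Raising the framing of the $j^{th}$ handle by one adds $1$ to $L_{jj}$. Moving its framed attaching circle by a regular homotopy with one self-crossing, with double point loop $g$, adds $\pm(g+g^{-1})$ to $L_{jj}$. The sign is that of the double point, and the other entries do not change.
\end{enumerate}

For (L3), insert the track of the homotopy in a collar below the handle.

\begin{df}
Let $F$ be the free group on $\mu$ and $y$. A presentation
$$\Gamma=\langle \mu,y\mid r_0,r_1,\dots,r_k\rangle$$
is \textbf{admissible} if $y$ has exponent sum $\pm1$ in $r_0$ and $r_1,\dots,r_k\in[F,F]$.
\end{df}

In this case $\mu$ normally generates $\Gamma$ and generates $H_1(\Gamma)\cong\Z$.

\begin{prop}\label{prop:handle}
For every admissible presentation there is a knot $R$ bounding a smooth nullhomologous disk in $X_k$ whose exterior $V$ is a handlebody realizing the presentation, such that
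\begin{enumerate}
\item the belt circles $\xi_0,\dots,\xi_k$ of the $2$-handles lie in $S^3-R$ and form an unlink in $S^3$, and
\item $V$ has an intersection matrix $L$ with $\langle Lv,v\rangle\geq\frac12\|v\|^2$ for every unitary representation $H$ of $\Gamma$ and every $v\in H^{k+1}$.
\end{enumerate}
\end{prop}

\begin{proof}
Draw $X_k$ as a dotted circle $Y$, a meridian $c_0$ of $Y$ with any framing, and a distant $(+1)$-framed unlink $c_1,\dots,c_k$. Add a distant dotted circle $O$. Identify $\pi_1(S^3-(O\cup Y))$ with $F$, so that $\mu$ and $y$ are meridians of $O$ and $Y$.

Pushing a finger of $c_j$ across $O$ multiplies its class by a conjugate of $\mu^{\pm1}$, and every conjugate arises in this way. Modulo the normal closure of $\mu$ we have $r_0=y^{\pm1}$ and $r_1=\dots=r_k=1$. So finitely many finger moves make each $c_j$ represent $r_j$. Let $V$ be the resulting handlebody.

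Once $O$ is erased, these moves are isotopies. Hence $V$ is the exterior of a disk in $X_k$, whose boundary $R$ is the image of $O$. The disk is nullhomologous because $c_1,\dots,c_k$ carry $H_2(X_k)$ and have linking number zero with $O$. The belt circles are meridians of the $c_j$, and in the original diagram these form an unlink in $\partial X_k$. This gives (1).

We now modify $V$ to achieve (2). Let $g=h\mu h^{-1}$ and $j\geq1$. Band $c_j$, along the path $h$, to an untwisted Whitehead double of a small meridian of $O$. This does not change the class of $c_j$ in $F$. After $O$ is erased the double is an unknot in a small ball, so the diagram of $X_k$ is unchanged up to isotopy. The new circle differs from the old one by a crossing change with double point loop $g$. Keep the framing coefficient $+1$, so that $L_{jj}$ still has augmentation $1$. By (L3), the appropriate choice of clasp then adds $2-g-g^{-1}$ to $L_{jj}$. We are also free to raise the framing of $c_0$. Neither operation affects (1).

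Choose conjugates $g_1,\dots,g_m$ of $\mu$ which generate $\Gamma$. For $v=(v_0,v')\in H\oplus H^k$ put
$$\delta(v')^2=\sum_i\|(g_i-1)v'\|^2=\sum_i\langle(2-g_i-g_i^{-1})v',v'\rangle .$$
If $h\in\Gamma$ has word length $l$ in the $g_i$, then $\|(h-1)v'\|\leq l\,\delta(v')$. The block of $L$ indexed by $1,\dots,k$ augments to the identity matrix. So, before the modifications, there is an integer $C>0$, independent of $H$, with
\begin{align*}
\langle Lv,v\rangle&\geq\|v'\|^2-C\,\delta(v')\|v'\|-C\|v_0\|\|v'\|-C\|v_0\|^2\\
&\geq\tfrac12\|v'\|^2-C^2\delta(v')^2-(C^2+C)\|v_0\|^2 .
\end{align*}
Raise the framing of $c_0$ by $C^2+C+1$, and perform the clasp operation $C^2$ times for each $g_i$ and each $j\geq1$. This adds $(C^2+C+1)\|v_0\|^2+C^2\delta(v')^2$ to the left side, which gives (2).
\end{proof}

Turning $V$ upside down shows that $\pi_1(M_R)\to\Gamma$ is onto, with kernel normally generated by the $\xi_j$. The $\xi_j$ bound disjoint embedded disks in $V$, namely the cocores. In particular they have linking number zero with $R$.

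\section{An obstruction arising from $L^2$-signatures}\label{sec:obstruction}

Recall that a group is PTFA if it has a finite normal series with torsion-free abelian quotients. For a topological $4$-manifold $W$ and a homomorphism $\phi:\pi_1(W)\to Q$, the difference
$$\rho(\partial W,\phi)=\sigma^{(2)}(W,\phi)-\sigma(W)$$
of the $L^2$-signature and the ordinary signature depends only on $\partial W$ and the restriction of $\phi$ \cite[Section 5]{COT1}. Write $\rho_0(J)$ for the invariant of $M_J$ with its abelianization. It is additive under connected sum, and its values on the two trefoils are $\pm4/3$. We need three standard facts.

\begin{enumerate}[(R1)]
\item For each closed $3$-manifold $M$ there is a constant $C_M$ with $|\rho(M,\phi)|\leq C_M$ for all $\phi$ \cite{ChG}.
\item If $Q$ is PTFA, then the $L^2$-Betti number $b_2^{(2)}(W,\phi)$ is at most $b_2(W)$ \cite{COT1,Cha}.
\item Let $M'$ be obtained from a closed $3$-manifold $M$ by replacing neighborhoods of framed curves with copies of $E_J$, as in an infection. Let $\phi':\pi_1(M')\to Q$, with $Q$ PTFA, have abelian image on each copy of $\pi_1(E_J)$. Then $\phi'$ induces $\phi:\pi_1(M)\to Q$, agreeing with $\phi'$ away from the curves, and
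$$\rho(M',\phi')=\rho(M,\phi)+m\,\rho_0(J),$$
where $m$ is the number of copies on which $\phi'$ is nontrivial \cite[Proposition 3.2]{COT2}, \cite[Lemma 2.3]{CHL}.
\end{enumerate}

The part of $\Gamma$ that every definite filling retains is described by towers of covers like those in Agol's RFRS condition \cite{Ag}.

\begin{df}\label{def:visible}
A subgroup $N$ of a group $\Gamma$ is \textbf{accessible} if there is a chain
$$\Gamma=N_0\supset N_1\supset\dots\supset N_m=N$$
in which $N_{i+1}=f_i^{-1}(e_i\Z)$ for some homomorphism $f_i:N_i\to\Z$ and some integer $e_i\geq1$. An element of $\Gamma$ is \textbf{visible} if it lies outside some accessible subgroup.
\end{df}

Accessible subgroups have finite index. Their preimages under homomorphisms are accessible, as are their finite intersections and their own accessible subgroups.

\begin{thm}\label{thm:rigid}
Let $\Gamma$, $R$, $V$ and the $\xi_j$ be as in Proposition~\ref{prop:handle}, and suppose that $\rho_0(J)>C_{M_R}$. Let $K$ be obtained by infecting $R$ by $J$ along an unlink $\xi_0\cup\dots\cup\xi_k\cup\eta$. If $\eta$ represents a visible element of $\Gamma$, then $M_K$ bounds no positive-definite topological $4$-manifold.
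\end{thm}

For the rest of this section, suppose that $M_K=\partial W$ with $W$ positive-definite. Put $b=b_2(W)=\sigma(W)$ and $\pi=\pi_1(W)$. Let $\pi^{(n)}$ denote the \emph{rational} derived series, so that $\pi^{(0)}=\pi$ and $\pi^{(n+1)}$ is the kernel of $\pi^{(n)}\to H_1(\pi^{(n)};\Q)$. The quotients $Q_n=\pi/\pi^{(n)}$ are PTFA. Since the intersection form of $W$ is nondegenerate, $H_1(M_K;\Q)\to H_1(W;\Q)$ is injective. Hence the meridian of $K$ has infinite order in $Q_n$ for $n\geq1$.

\begin{lem}\label{lem:die}
For every $n$, each copy of $\pi_1(E_J)$ maps trivially to $Q_n$.
\end{lem}

\begin{proof}
This is clear for $n=0$. If it holds for $n$, then each copy has abelian image in $Q_{n+1}$. By (R2), $\sigma^{(2)}(W)\leq b$ over $Q_{n+1}$, so the $\rho$-invariant of $M_K$ is non-positive. Now (R1) and (R3) give $m\,\rho_0(J)\leq C_{M_R}$, and so $m=0$.
\end{proof}

Thus $\pi_1(M_K)\to Q_n$ induces a homomorphism $\pi_1(M_R)\to Q_n$ which kills $\eta$ and every $\xi_j$. It descends to
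$$\psi_n:\Gamma\to Q_n,\qquad\text{with }\psi_n(\eta)=1 .$$
The kernels of the $\psi_n$ decrease with $n$. We will show that they eventually lie in any given accessible subgroup.

Fix $n\geq1$ and write $Q=Q_n$. Let $P$ be the presentation complex of $\Gamma$, and let $\tld{P}$ be its $Q$-cover determined by $\psi_n$, which may be disconnected.

\begin{lem}\label{lem:inequality}
Every $g\in\ker\psi_{n+1}$ is represented by an edge loop in $P$ whose lift $\tld\gamma$ to $\tld P$ has the following property. There is a constant $C$ such that every finitely supported $1$-cochain $\alpha$ on $\tld P$ satisfies
\begin{equation}\label{eq:key}
\sum_{q\in Q}|\alpha(q\tld\gamma)|^2\leq C^2\,\|d\alpha\|^2,
\end{equation}
where $d$ is the coboundary and the norm is the $\ell^2$-norm.
\end{lem}

\begin{proof}
Represent $g$ by a knot $\gamma\subset M_R$ which misses the infection curves and the $2$-handles of $V$. It collapses to an edge loop in $P$, and it also lies in $M_K$. Attach a $2$-handle along $\gamma$ to each of $W$ and $V$, using the same framing, to obtain $W_\gamma$ and $V_\gamma$. The homomorphisms to $Q$ extend over both.

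Since $\gamma$ lies in $\pi^{(n+1)}$, its lift to the $Q$-cover of $W$ is rationally nullhomologous. So there is a class $e\in H_2(W_\gamma;\Q Q)$ consisting of the core of the new handle and a chain in the cover of $W$. Lowering the framing by one subtracts $1$ from the equivariant self-intersection $\lambda(e,e)\in\Q Q$. Choose the framing so negative that $\lambda(e,e)\leq-1$ as an operator on $\ell^2Q$. Then $\lambda(e,e)$ is invertible in the von Neumann algebra of $Q$, and $e$ spans a negative-definite orthogonal summand of dimension one. By (R2) its complement has dimension at most $b$. Therefore
$$\sigma^{(2)}(W_\gamma)\leq b-1.$$

The knot $\gamma$ is nullhomologous in $M_R$ and in $M_K$, because it dies in $Q_1$. After lowering the framing further if necessary, we have $\sigma(W_\gamma)=b-1$ and $\sigma(V_\gamma)=k-1$. Thus $\rho(\partial W_\gamma)\leq0$. By Lemma~\ref{lem:die} and (R3), $\rho(\partial V_\gamma)=\rho(\partial W_\gamma)$. We conclude that
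\begin{equation}\label{eq:sig}
\sigma^{(2)}(V_\gamma)\leq k-1 .
\end{equation}

Write the $\ell^2$-chains of $V_\gamma$ in degree two as pairs $(u,v)\in(\ell^2Q)^{k+1}\oplus\ell^2Q$, where $v$ records the new handle. Let $Z$ be the closed subspace of cycles. The image of $\psi_n$ is infinite, so $b_0^{(2)}(V_\gamma)=0$. Hence the von Neumann dimension of $Z$ is at least $\chi(V_\gamma)=k+1$. Let $E\subset Z$ be the spectral subspace on which the intersection form is non-positive. Then $\sigma^{(2)}(V_\gamma)\geq\dim Z-2\dim E$, so \eqref{eq:sig} gives $\dim E\geq1$.

By (L1), (L2) and Proposition~\ref{prop:handle}(2), there is a constant $C_1$ such that every $(u,v)\in E$ satisfies
$$0\geq\tfrac12\|u\|^2-C_1\|u\|\|v\|-C_1\|v\|^2 .$$
So $\|u\|\leq C\|v\|$ on $E$ for some constant $C$. The projection $E\to\ell^2Q$, $(u,v)\mapsto v$, is therefore injective with closed image. The image is $Q$-invariant and has dimension at least one, so it is all of $\ell^2Q$.

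We have shown that for every $v\in\ell^2Q$ there is an $\ell^2$-chain $u$ on $\tld P$ with
$$\partial u=-\sum_q v(q)\,q\tld\gamma\qquad\text{and}\qquad\|u\|\leq C\|v\|.$$
Evaluating $\alpha$ on this equation gives
$$\Big|\sum_q v(q)\,\alpha(q\tld\gamma)\Big|=|d\alpha(u)|\leq C\|v\|\,\|d\alpha\| .$$
As $v$ is arbitrary, \eqref{eq:key} follows.
\end{proof}

\begin{lem}\label{lem:folner}
Let $N\subset\Gamma$ be a subgroup of finite index containing $\ker\psi_n$. Then every homomorphism $f:N\to\Z$ vanishes on $\ker\psi_{n+1}$.
\end{lem}

\begin{proof}
Let $g\in\ker\psi_{n+1}$ and take $\tld\gamma$ as in Lemma~\ref{lem:inequality}, starting at the base point. The component $\overline P$ of $\tld P$ containing it is the cover corresponding to $\ker\psi_n$. The group $\overline N=N/\ker\psi_n$ acts freely and cocompactly on $\overline P$. It is solvable, hence amenable.

Represent $f$ by a cocycle on the finite complex $\overline P/\overline N$, and lift this to a cocycle $\alpha$ on $\overline P$. Then $\alpha$ is bounded, and $\alpha(q\tld\gamma)=f(g)$ for all $q\in\overline N$. Choose a finite set $D$ of edges which contains those of $\tld\gamma$ and meets every $\overline N$-orbit of edges. For a finite set $\Phi\subset\overline N$, let $\alpha_\Phi$ equal $\alpha$ on $\Phi D$ and vanish on all other edges of $\tld P$.

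For $\alpha_\Phi$ the left side of \eqref{eq:key} is at least $|\Phi|\,f(g)^2$. The cochain $d\alpha_\Phi$ is bounded independently of $\Phi$. It is supported on $2$-cells having one edge in $\Phi D$ and another outside it. As $\Phi$ runs through a F{\o}lner sequence, the number of such cells is $o(|\Phi|)$. Hence $f(g)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Suppose that $W$ exists, and take a chain $N_0\supset\dots\supset N_m$ as in Definition~\ref{def:visible}. Certainly $N_0\supset\ker\psi_1$. By Lemma~\ref{lem:folner} and induction, $N_i\supset\ker\psi_{i+1}$ for all $i$. Since every $\psi_n$ kills $\eta$, it lies in every accessible subgroup. This contradicts its visibility.
\end{proof}

\section{Undecidability of sliceness in a connected sum of $\cp$'s}\label{sec:undecidable}

Say that an element of a group \textbf{survives} if it has nontrivial image in some finite solvable quotient. The following is proved in Appendix~\ref{sec:groups}.

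\begin{prop}\label{prop:groups}
Let $\Pi$ be a finitely presented group. There are an admissible presentation of a group $\Gamma$ with $k=14$, an element $x\in F$, and a polynomial-time map $w\mapsto\zeta_w$ from words in the generators of $\Pi$ to $F$, such that
\begin{enumerate}
\item if $w=1$ in $\Pi$, then $\zeta_w=1$ in $\Gamma$, and
\item if $w$ survives in $\Pi$, then $[\zeta_w,x]$ is visible in $\Gamma$.
\end{enumerate}
\end{prop}

Given $\Pi$, apply Proposition~\ref{prop:handle} to this presentation. Let $J$ be a connected sum of an even number of trefoils with $\rho_0(J)>C_{M_R}$. Then $J$ has Arf invariant zero. Fix a diagram of $R\cup\xi_0\cup\dots\cup\xi_{14}$, together with based loops in $S^3-R$ representing $\mu$ and $y$.

For a word $w$, draw a knot $\eta_w$ which follows these loops according to the word $[\zeta_w,x]$. Choose its self-crossings to be descending, and let it pass over every $\xi_j$. These choices do not affect its homotopy class in $S^3-R$, and they make $\xi_0\cup\dots\cup\xi_{14}\cup\eta_w$ an unlink. For fixed $\Pi$, this diagram is produced in time polynomial in the length of $w$. Let $K_w$ be the result of infecting $R$ by $J$ along this unlink.

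\begin{prop}\label{prop:reduction}
If $w=1$ in $\Pi$, then $K_w$ is topologically slice in $X_{14}$, and there is a smooth positive-definite cobordism from a homology sphere to $M_{K_w}$. If $w$ survives in $\Pi$, then $M_{K_w}$ bounds no positive-definite topological $4$-manifold.
\end{prop}

\begin{proof}
If $w=1$, then the loop $\zeta_w$ bounds a singular disk in $V$. So $\eta_w$ bounds a singular disk made of two oppositely oriented copies of it and a singular planar surface in $S^3-R$. This disk is trivial in $H_2(X_{14},\partial X_{14})$, and Proposition~\ref{prop:absorb} applies. The second assertion is Theorem~\ref{thm:rigid}.
\end{proof}

We quote the following theorem of Kharlampovich, Myasnikov and Sapir.

\begin{thm}[\cite{KMS}]\label{thm:kms}
For every recursive function $f$ there is a finitely presented, residually finite, solvable group whose word problem has time complexity at least $f$.
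\end{thm}

\begin{thm}\label{thm:main}
No algorithm decides, from a diagram of a knot $K\subset S^3$, whether $K\in\PT$. For each fixed $k\geq 14$, no algorithm decides whether $K$ is topologically slice in a punctured $\#_k\cp$.
\end{thm}

\begin{proof}
Suppose that one of these properties is decidable. Consider the algorithm which takes diagrams of a knot $R$, an unlink in its complement and a knot $J$, draws the infected knot, and decides whether it has the property. Unlinks are recognizable, so we may assume that this algorithm halts on every input. Its running time is bounded by an increasing recursive function $T$ of the size of the input.

Let $\Pi$ be any finitely presented, residually finite, solvable group. Every nontrivial element of $\Pi$ survives. By Proposition~\ref{prop:reduction}, $K_w$ has the property if and only if $w=1$. So there is a polynomial $p$, depending on $\Pi$, such that the word problem of $\Pi$ for words of length $n$ is solvable in time $p(n)+T(p(n))$. The function $T$ does not depend on $\Pi$, and $f(n)=2^nT(2^n)$ outgrows all of these bounds. This contradicts Theorem~\ref{thm:kms}.
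\end{proof}

\begin{cor}\label{cor:3mfd}
No algorithm decides whether a closed oriented $3$-manifold $M$ bounds a positive-definite topological $4$-manifold. No algorithm decides whether there is a smooth positive-definite cobordism from some homology sphere to $M$.
\end{cor}

\begin{proof}
By (F1), the second property implies the first. By Proposition~\ref{prop:reduction}, $M_{K_w}$ has both properties if $w=1$, and neither if $w$ survives. Now argue as above.
\end{proof}

\begin{rmk}
For all but finitely many $\omega\in S^1$, the $\omega$-twisted second homology of $V$ has dimension $\chi(V)=14$. Its intersection form is positive-definite by Proposition~\ref{prop:handle}. So the signature function of $R$ vanishes away from finitely many points. The same holds for every $K_w$, because the infection curves have linking number zero with $R$.
\end{rmk}

\section{A characterization by signatures}\label{sec:signatures}

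Let $S$ be a Seifert matrix for $K$. For $\omega\in S^1-\{1\}$, let $\sigma_K(\omega)$ and $\nul_K(\omega)$ be the signature and the nullity of $(1-\omega)S+(1-\overline\omega)S^t$. We do not average at the roots of $\Delta_K$. The right-handed trefoil has $\sigma_K(-1)=-2$.

Put $\Lambda=\Z[t^{\pm1}]$. We use the following results of Borodzik and Friedl \cite{BF1,BF2}, with the sign of the Blanchfield form chosen to make (B2) hold.

\begin{enumerate}[(B1)]
\item The Blanchfield form of $K$ is presented by a Hermitian matrix $A$ over $\Lambda$ with $A(1)=I_p\oplus(-I_q)$ for some $p$ and $q$.
\item For any such $A$, the matrix $A(\omega)$ has nullity $\nul_K(\omega)$ and signature $\sigma_K(\omega)+p-q$.
\item One can take $q=0$ if and only if $K$ can be turned into a knot with Alexander polynomial one by changing only positive crossings.
\end{enumerate}

By (B2), the number of negative eigenvalues of $A(\omega)$ is
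\begin{equation}\label{eq:neg}
q-\tfrac12\big(\sigma_K(\omega)+\nul_K(\omega)\big).
\end{equation}

\begin{thm}\label{thm:sig}
A knot $K$ can be turned into a knot with Alexander polynomial one by changing only positive crossings if and only if $\sigma_K(\omega)+\nul_K(\omega)\leq0$ for all $\omega\in S^1-\{1\}$.
\end{thm}

\begin{cor}\label{cor:simple}
Suppose that $\Delta_K$ has no multiple root on the unit circle. Then $K\in\PT$ if and only if $\sigma_K(\omega)\leq 0$ for every unit complex number $\omega$ with $\Delta_K(\omega)\neq 0$.
\end{cor}

\begin{proof}
Necessity is the topological version of the signature obstruction \cite[Theorem 3.8]{CN}. Conversely, exactly one eigenvalue of $A(\omega)$ vanishes at a simple root, and it changes sign there. So the value of \eqref{eq:neg} at the root equals its value on one side, and Theorem~\ref{thm:sig} applies. Changing a positive crossing gives a nullhomologous concordance in a twice-punctured $\cp$ \cite[Section 2]{CTw}. Knots with Alexander polynomial one are topologically slice \cite[Theorem 11.7B]{FQ}. Hence $K$ is topologically slice in some $X_k$.
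\end{proof}

Let $\Lambda^+$ be the set of finite sums of elements $h\overline h$ with $h\in\Lambda$. Call $f\in\Lambda$ symmetric if $f=\overline f$.

\begin{lem}\label{lem:norms}
Let $f,g\in\Lambda$ be symmetric, with $f>0$ on $S^1$. Then $Nf+g\in\Lambda^+$ for all large integers $N$.
\end{lem}

\begin{proof}
Call a symmetric element dominant if its constant term is at least the sum of the absolute values of its other coefficients. Such an element is a sum of terms $1$ and $2\pm(t^j+t^{-j})$, so it lies in $\Lambda^+$.

Choose $0<\epsilon<\min f$. The function $\sqrt{f-\epsilon}$ is smooth and even, so its Fourier series is absolutely convergent and has real coefficients. Hence there are $h\in\Lambda$ and an integer $d\geq1$ such that the coefficients of $f-\epsilon-h\overline h/d^2$ have $\ell^1$-norm less than $\epsilon/2$. Then $Nf+g-\lfloor N/d^2\rfloor h\overline h$ differs from the constant $N\epsilon$ by at most $N\epsilon/2+O(1)$ in this norm. It is therefore dominant for large $N$.
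\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sig}]
Necessity follows from (B3) and \eqref{eq:neg}. For sufficiency, take $A$ as in (B1) with $q>0$, and regard it as a Hermitian form. By (B3) it is enough to show that $q$ can be lowered. Let $e$ be a standard basis vector with $A(e,e)(1)=-1$.

By \eqref{eq:neg}, every $A(\omega)$ has a negative eigenvalue. Its set of negative vectors is therefore nonempty and path-connected, and negativity is an open condition in $\omega$. So there is a continuous family of negative vectors over the upper semicircle which starts at $e$ and ends at a real vector. Extend it to $S^1$ by conjugation. Approximate it by a Laurent polynomial with rational coefficients and value $e$ at $1$, and clear denominators. This gives $u\in\Lambda^{p+q}$ with $A(u,u)<0$ on $S^1$ and $u(1)=ce$, where $c>0$.

Put $\tau=(1-t)(1-t^{-1})$ and $v=e+N\tau u$. A symmetric element vanishing at $1$ is divisible by $\tau$, so
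$$-1-A(v,v)=\tau\,(s_0+Ns_1+N^2\tau s_2),$$
where
$$\tau s_0=-1-A(e,e),\qquad s_1=-A(e,u)-A(u,e),\qquad s_2=-A(u,u).$$
We have $s_1(1)=2c>0$, and $s_2>0$ on $S^1$. So $s_1+m\tau s_2>0$ on $S^1$ for some integer $m$. By Lemma~\ref{lem:norms}, both terms on the right side of
$$s_0+Ns_1+N^2\tau s_2=\big(N(s_1+m\tau s_2)+s_0\big)+\tau\,N(N-m)s_2$$
lie in $\Lambda^+$ when $N$ is large. Hence $-1-A(v,v)=\sum_{i=1}^r h_i\overline{h}_i$ for some $h_i\in\Lambda$ with $h_i(1)=0$.

The vector $(v,h_1,\dots,h_r)$ has square $-1$ in $A\oplus I_r$, and it equals $(e,0)$ at $t=1$. Its orthogonal complement is a finitely generated projective $\Lambda$-module, hence is free. So $A\oplus I_r\cong(-1)\oplus A'$, where $A'(1)=I_{p+r}\oplus(-I_{q-1})$ in a suitable basis. Unimodular summands do not affect the linking form that a matrix presents. Thus $A'$ presents the Blanchfield form of $K$.
\end{proof}

\appendix
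\section{Some particular finitely presented groups}\label{sec:groups}

Here we prove Proposition~\ref{prop:groups}. The first two lemmas bound the numbers of generators and relators. The first is the embedding of B. H. Neumann and H. Neumann \cite{NN}. For a word $w$ in letters $z_1,\dots,z_n$, let $w^*$ be the word in $a$ and $b$ obtained by substituting
$$z_i\mapsto[\,b,\;a^{-3^i}ba^{3^i}\,].$$
For $\Pi=\langle z_1,\dots,z_n\mid r_1,\dots,r_d\rangle$, put $\Pi^*=\langle a,b\mid r_1^*,\dots,r_d^*\rangle$. If $w=1$ in $\Pi$, then $w^*=1$ in $\Pi^*$.

\begin{lem}\label{lem:NN}
If $w$ survives in $\Pi$, then $[w^*,a]$, and hence $w^*$, survives in $\Pi^*$.
\end{lem}

\begin{proof}
Let $B$ be a finite solvable quotient in which $w\neq1$, and let $g_i$ be the image of $z_i$. In a wreath product with a cyclic group, we let conjugation by the generator send a function $f$ to $j\mapsto f(j-1)$. In $B_1=B\wr\Z/|B|$, let $c$ be the generator and put $f_i(j)=g_i^{-j}$. Then $[c,f_i]$ is the constant function $g_i$.

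In the finite solvable group $B_1\wr\Z/3^{n+1}$, let $a$ be the generator. Let $b$ be the function with $b(0)=c$, with $b(3^i)=f_i$ for $1\leq i\leq n$, and with all other values trivial. The supports of $b$ and $a^{-3^i}ba^{3^i}$ can meet only at $0$. So $z_i^*$ is supported at $0$, with value $[c,f_i]$. The elements $z_i^*$ thus generate a copy of $B$, in which every $r_j^*$ is trivial and $w^*$ is not. A nontrivial function supported at $0$ does not commute with $a$.
\end{proof}

The next lemma uses double transitivity to save relators, as is done in \cite{GKKL}.

\begin{lem}\label{lem:eight}
For every finitely presented $\Pi$ there are a group $\Pi_0$ with two generators and eight relators and a polynomial-time map $w\mapsto w_0$ on words, such that $w=1$ implies $w_0=1$, and $w_0$ survives whenever $w$ does.
\end{lem}

\begin{proof}
Choose a prime $\ell>d$ and a primitive root $e$ modulo $\ell$. Let $\Pi'$ have generators $a,b,s,t$ and the eight relators
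$$t^\ell,\quad sts^{-1}t^{-e},\quad[s,a],\quad[s,b],\quad[a,tat^{-1}],\quad[a,tbt^{-1}],\quad[b,tbt^{-1}],\quad\prod_{j=1}^d t^jr_j^*t^{-j}.$$
Conjugating by powers of $s$ and $t$ shows that the subgroups $H_j=t^j\langle a,b\rangle t^{-j}$, for $j\in\Z/\ell$, commute with one another. The last relator expresses $t^jr_j^*t^{-j}$ in terms of the $H_i$ with $i\neq j$. Hence each $r_j^*$ is central in $H_0$. If $w=1$ in $\Pi$, then $w^*$ is central in $H_0$, and so $w'=[w^*,a]$ is trivial in $\Pi'$.

Suppose instead that $w$ survives. By Lemma~\ref{lem:NN}, $w'$ is nontrivial in a finite solvable quotient $B$ of $\Pi^*$. Map $\Pi'$ to the wreath product of $B$ with the affine group of $\Z/\ell$, by placing $a$ and $b$ in coordinate $0$ and letting $t$ and $s$ act by $j\mapsto j+1$ and $j\mapsto ej$. This group is finite and solvable, so $w'$ survives in $\Pi'$.

Now take $\Pi_0=(\Pi')^*$ and $w_0=(w')^*$, and apply Lemma~\ref{lem:NN} again.
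\end{proof}

Write $\Pi_0=\langle a,b\mid u_1,\dots,u_8\rangle$. Next we centralize the associated subgroup of Mihailova \cite{Mi}. Let $G$ have the five generators $a_1,b_1,a_2,b_2,s$ and the fourteen relators
$$[a_1,a_2],\ \ [a_1,b_2],\ \ [b_1,a_2],\ \ [b_1,b_2],\ \ [s,a_1a_2],\ \ [s,b_1b_2],\ \ [s,u_j(a_1,b_1)]\quad(1\leq j\leq8).$$
Put $\kappa_w=[w_0(a_1,b_1),s]$.

\begin{lem}\label{lem:G}
If $w=1$ in $\Pi$, then $\kappa_w=1$ in $G$. If $w$ survives, then $\kappa_w$ is visible in $G$.
\end{lem}

\begin{proof}
Conjugating $u_j(a_1,b_1)$ by a word in $a_1,b_1$ has the same effect as conjugating it by that word in $a_1a_2,\,b_1b_2$. So $s$ commutes with all such conjugates, which proves the first assertion.

For the second, let $\beta:\Pi_0\to B$ be a surjection to a finite solvable group with $\beta(w_0)\neq1$. Let $B\times B$ act on the additive group $\Z[B]$ by $(g,h)\cdot[c]=[gch^{-1}]$. Define $G\to\Z[B]\rtimes(B\times B)$ by using $\beta$ on each of the pairs $a_1,b_1$ and $a_2,b_2$, and sending $s$ to $[1]$. Then $\kappa_w$ maps to $[\beta(w_0)]-[1]$.

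We claim that the kernel $G_1$ of $G\to B\times B$ is accessible. Pull back to the free group on $a,b$ a subnormal series of $B$ with cyclic quotients. Every term is free, so its map to the cyclic quotient lifts to $\Z$. Hence the last term is accessible in the free group. The subgroup $G_1$ is the intersection of its preimages under the two projections of $G$ to that free group, which proves the claim.

The coefficient of $[\beta(w_0)]$ defines a homomorphism $f:G_1\to\Z$ with $f(\kappa_w)=1$. So $\kappa_w$ lies outside the accessible subgroup $f^{-1}(2\Z)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:groups}]
Put $p=500$, $q=501$ and $x=\mu y$. For $1\leq l\leq5$, let $g_l=[x^{3^l},y^{3^l}]$. Substitute $g_1,\dots,g_5$ for the generators of $G$. This turns the relators of $G$ into words $r_1,\dots,r_{14}\in[F,F]$, and it turns $\kappa_w$ into a word $\zeta_w$. The presentation
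$$\Gamma=\langle\mu,y\mid x^py^{-q},\,r_1,\dots,r_{14}\rangle$$
is admissible. The substitution defines a homomorphism $G\to\Gamma$, so (1) follows from Lemma~\ref{lem:G}.

Let $N$ be the kernel of the map $\Gamma\to\Z/p\times\Z/q$ with $x\mapsto(1,0)$ and $y\mapsto(0,1)$. It is the preimage of $pq\Z$ under abelianization, so it is accessible. We will construct a homomorphism $\theta:N\to G$ taking $[\zeta_w,x]$ to $\kappa_w$. Then (2) follows from Lemma~\ref{lem:G} by pulling back accessible subgroups.

The kernel of $\Z/p*\Z/q\to\Z/p\times\Z/q$ is free on the elements $c_{i,j}=[x^i,y^j]$ with $i\in\Z/p$ and $j\in\Z/q$ both nonzero. The other $c_{i,j}$ are trivial. Define $\theta$ on this kernel by sending $c_{3^l,3^l}$ to the $l^{th}$ generator of $G$ and every other $c_{i,j}$ to $1$. Then $\theta(r_j)=1$ and $\theta(\zeta_w)=\kappa_w$.

Let $h=x^my^n$, where $(m,n)\neq(0,0)$ in $\Z/p\times\Z/q$. We claim that the five elements $\theta(hg_lh^{-1})$ lie in a cyclic subgroup. Direct expansion gives
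$$h\,c_{i,j}\,h^{-1}=c_{m,n}\;c_{m+i,n}^{-1}\;c_{m+i,n+j}\;c_{m,n+j}^{-1}.$$
So all indices that occur lie in $(m,n)+D\times D$, where $D=\{0,3,9,27,81,243\}$. The differences of ordered pairs of distinct elements of $D$ are pairwise distinct modulo $p$, and also modulo $q$. If $(m,n)+D\times D$ contained two of the pairs $(3^l,3^l)$, it would follow that $m=0$ and $n=0$. Hence at most one generator of $G$ occurs, which proves the claim.

The words $r_j$ and $\zeta_w$ are commutators of words in the $g_l$. So for every such $h$,
$$\theta(hr_jh^{-1})=1\qquad\text{and}\qquad\theta(h\zeta_wh^{-1})=1 .$$
The elements $x^my^n$ are coset representatives for the kernel. By the first equation, $\theta$ kills the normal closure of the $r_j$ in $\Z/p*\Z/q$, and so it induces a homomorphism $N\to G$. By the second equation with $h=x$, we have $\theta([\zeta_w,x])=\theta(\zeta_w)=\kappa_w$.
\end{proof}

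\begin{thebibliography}{KMRS}

\bibitem[Ag]{Ag} I. Agol, \emph{Criteria for virtual fibering}, J. Topol. \textbf{1} (2008).

\bibitem[BF1]{BF1} M. Borodzik and S. Friedl, \emph{The unknotting number and classical invariants, I}, Algebr. Geom. Topol. \textbf{15} (2015).

\bibitem[BF2]{BF2} M. Borodzik and S. Friedl, \emph{On the algebraic unknotting number}, Trans. London Math. Soc. \textbf{1} (2014).

\bibitem[Cha]{Cha} J. C. Cha, \emph{Topological minimal genus and $L^2$-signatures}, Algebr. Geom. Topol. \textbf{8} (2008).

\bibitem[ChG]{ChG} J. Cheeger and M. Gromov, \emph{Bounds on the von Neumann dimension of $L^2$-cohomology and the Gauss--Bonnet theorem for open manifolds}, J. Differential Geom. \textbf{21} (1985).

\bibitem[CFT]{CFT} T. D. Cochran, S. Friedl and P. Teichner, \emph{New constructions of slice links}, Comment. Math. Helv. \textbf{84} (2009), 617--638.

\bibitem[CG]{CG} T. D. Cochran and R. E. Gompf, \emph{Applications of Donaldson's theorems to classical knot concordance, homology $3$-spheres and property P}, Topology \textbf{27} (1988).

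\bibitem[CHH]{CHH} T. D. Cochran, S. Harvey and P. Horn, \emph{Filtering smooth concordance classes of topologically slice knots}, Geom. Topol. \textbf{17} (2013).

\bibitem[CHL]{CHL} T. D. Cochran, S. Harvey and C. Leidy, \emph{Knot concordance and higher-order Blanchfield duality}, Geom. Topol. \textbf{13} (2009).

\bibitem[COT1]{COT1} T. D. Cochran, K. E. Orr and P. Teichner, \emph{Knot concordance, Whitney towers and $L^2$-signatures}, Ann. of Math. \textbf{157} (2003).

\bibitem[COT2]{COT2} T. D. Cochran, K. E. Orr and P. Teichner, \emph{Structure in the classical knot concordance group}, Comment. Math. Helv. \textbf{79} (2004).

\bibitem[CTe]{CTe} T. D. Cochran and P. Teichner, \emph{Knot concordance and von Neumann $\rho$-invariants}, Duke Math. J. \textbf{137} (2007), 337--379.

\bibitem[CTw]{CTw} T. D. Cochran and E. Tweedy, \emph{Positive links}, Algebr. Geom. Topol. \textbf{14} (2014); arXiv:1303.6691.

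\bibitem[CN]{CN} A. Conway and M. Nagel, \emph{Stably slice disks of links}, J. Topol. \textbf{13} (2020).

\bibitem[F1]{F1} M. H. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982), 357--453.

\bibitem[F2]{F2} M. H. Freedman, \emph{A new technique for the link slice problem}, Invent. Math. \textbf{80} (1985), 453--465.

\bibitem[FQ]{FQ} M. H. Freedman and F. Quinn, \emph{Topology of $4$-manifolds}, Princeton University Press, 1990.

\bibitem[GS]{GS} R. E. Gompf and A. I. Stipsicz, \emph{$4$-manifolds and Kirby calculus}, Amer. Math. Soc., 1999.

\bibitem[GGS]{GGS} F. Gonz\'alez-Acu\~na, C. McA. Gordon and J. Simon, \emph{Unsolvable problems about higher-dimensional knots and related groups}, arXiv:0908.4009.

\bibitem[GKKL]{GKKL} R. M. Guralnick, W. M. Kantor, M. Kassabov and A. Lubotzky, \emph{Presentations of finite simple groups: a quantitative approach}, J. Amer. Math. Soc. \textbf{21} (2008).

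\bibitem[KLR]{KLR} M. Kegel, S. Y. Li and Q. Ren, \emph{Small undecidable groups and unrecognizable $4$-manifolds}, arXiv:2609.10461.

\bibitem[KMS]{KMS} O. Kharlampovich, A. Myasnikov and M. Sapir, \emph{Algorithmically complex residually finite groups}, Bull. Math. Sci. \textbf{7} (2017); arXiv:1204.6506.

\bibitem[KMRS]{KMRS} A. Kjuchukova, A. N. Miller, A. Ray and S. Sakall{\i}, \emph{Slicing knots in definite $4$-manifolds}, arXiv:2112.14596.

\bibitem[Ma]{Ma} A. A. Markov, \emph{Insolubility of the problem of homeomorphy}, Dokl. Akad. Nauk SSSR \textbf{121} (1958).

\bibitem[MRST]{MRST} A. de Mesmay, Y. Rieck, E. Sedgwick and M. Tancer, \emph{The unbearable hardness of unknotting}, Adv. Math. \textbf{381} (2021).

\bibitem[Mi]{Mi} K. A. Mihailova, \emph{The occurrence problem for direct products of groups}, Dokl. Akad. Nauk SSSR \textbf{119} (1958).

\bibitem[NN]{NN} B. H. Neumann and H. Neumann, \emph{Embedding theorems for groups}, J. London Math. Soc. \textbf{34} (1959).

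\end{thebibliography}

\end{document}
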